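\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,mathtools,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\newcommand{\defi}[1]{{\bf\upshape\sffamily #1}}
\newcommand{\bbz}{\mathbb{Z}}
\newcommand{\bbq}{\mathbb{Q}}
\newcommand{\bbf}{\mathbb{F}}
\newcommand{\kk}{\mathbf{k}}
\newcommand{\HH}{\mathbf{H}}
\newcommand{\cC}{\mathcal{C}}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Sym}{Sym}

\title{Steenrod Operations and Carlsson's Conjecture in Generic Degrees}
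\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Carlsson's conjecture predicts that a finite complex with a free action of $(\bbz/p\bbz)^r$ has total mod $p$ Betti number at least $2^r$. For odd $p$, the corresponding statements for chain complexes and differential modules are false. We prove the conjecture, for every odd prime and every rank, for all complexes whose reduced homology avoids a fixed periodic set of degrees of arbitrarily small density. No assumption is made on cup products or on the action on homology. The proof cuts the cochain complex into blocks, passes to a $p$-adic limit, and uses Steenrod operations to construct a substitute for a multigrading. As a further application, we determine the free $p$-rank of symmetry of almost every product of spheres.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $E=(\bbz/p\bbz)^r$. By a \defi{free $E$-complex} we mean a nonempty, finite-dimensional $E$-CW complex $X$ on which $E$ acts freely. Carlsson \cite{Car86} conjectured that
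\[
b(X):=\sum_i\dim_{\bbf_p}H_i(X;\bbf_p)\geq 2^r .
\]
This conjecture is one of the main reasons for studying ranks of free complexes. Avramov--Buchweitz--Iyengar \cite{ABI} formulated its algebraic counterpart for differential modules with a free flag. Walker \cite{Wal} used Adams operations to prove the bound $2^r$ for free resolutions over a large class of rings. VandeBogert \cite{V24}, viewing flags as perturbations of complexes, extended this to $\bbz/2\bbz$-graded flags with homology in one parity. More recently, VandeBogert \cite{V26} proved the bound for all flags over regular rings of characteristic $2$, and with it Carlsson's conjecture for $p=2$.

For odd $p$, no argument that sees only the chain complex of $X$ can succeed. Iyengar--Walker \cite{IW} constructed, for $r\geq 8$, finite free $\bbf_pE$-complexes with nonzero homology of total dimension less than $2^r$. These complexes do not come from spaces \cite{RS}, and the conjecture remains open. For arbitrary $X$ there are lower bounds linear in $r$ (see \cite{AP}), and the inequality $b(X)^{p-1}\geq p^r$ is announced in \cite{V26} as joint work with Walker. The sharp bound is known for certain products of spheres: for equal dimensions \cite{Car82,AB}, for large and nearly equal dimensions \cite{OY}, and for $p$ large compared to $\dim X$ \cite{Han}.

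\subsection{Carlsson's Conjecture in Generic Degrees}

We prove the sharp bound in every rank under a hypothesis that involves only the \emph{degrees} in which $X$ has homology.

\begin{theorem}\label{thm:main}
Let $p$ be an odd prime, $r\geq1$, and $\varepsilon>0$. There is a set $Z\subset\bbz$ of density less than $\varepsilon$, which is a union of residue classes modulo a power of $p$, with the following property. If $X$ is a free $(\bbz/p\bbz)^r$-complex and $\widetilde H_i(X;\bbf_p)=0$ for all $i\in Z$, then
\[
\sum_i\dim_{\bbf_p}H_i(X;\bbf_p)\geq 2^r .
\]
\end{theorem}

The set $Z$ does not depend on $X$ or on its dimension. It consists of the integers that are $p$-adically close to one of finitely many rational numbers. Theorem \ref{thm:main} follows by compactness from a more precise statement. Here $\bbz_{(p)}=\bbq\cap\bbz_p$.

\begin{theorem}\label{thm:limit}
Let $p$ be odd, and let $X_1,X_2,\dots$ be free $(\bbz/p\bbz)^r$-complexes with $b(X_n)=\rho$. Let $d_{n,1}\leq\dots\leq d_{n,\rho}$ be the degrees of a homogeneous basis of $H_*(X_n;\bbf_p)$. Assume that, for each $i$, the sign $\epsilon_i=(-1)^{d_{n,i}}$ is independent of $n$ and $d_{n,i}$ converges to some $d_i\in\bbz_p$. If there is a coset $\gamma$ of $\bbz_{(p)}$ in $\bbz_p$ such that
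\[
\sum_{d_i\in\gamma}\epsilon_i\not\equiv0\pmod p,
\]
then $\rho\geq2^r$.
\end{theorem}

In particular, the conjecture holds for almost every member of any family of spaces whose homology degrees vary linearly.

\begin{cor}\label{cor:families}
Fix an odd prime $p$, a rank $r$, and nonconstant affine-linear functions $L_1,\dots,L_m\colon\bbz^s\to\bbz$. For all $\mathbf n\in\mathbb N^s$ outside a set of density zero, Carlsson's conjecture holds for every free $(\bbz/p\bbz)^r$-complex whose reduced mod $p$ homology is concentrated in the degrees $L_1(\mathbf n),\dots,L_m(\mathbf n)$.
\end{cor}

For example, for fixed $j\geq0$ and almost all $n$, the conjecture holds for every closed $(n-1)$-connected smooth manifold of dimension $2n+j$ with a smooth free action.

Hanke \cite{Han} conjectured that, for odd $p$, only the odd-dimensional factors of a product of spheres contribute to its free $p$-rank of symmetry, and proved this for $p$ large compared to the dimension. Our method gives this refinement at each odd prime for almost all dimensions.

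\begin{cor}\label{cor:spheres}
Fix an odd prime $p$ and $k\geq1$. For all $(n_1,\dots,n_k)\in\mathbb N^k$ outside a set of density zero, the largest $r$ for which some free $(\bbz/p\bbz)^r$-complex has the mod $p$ Betti numbers of $S^{n_1}\times\dots\times S^{n_k}$ equals the number of odd $n_j$.
\end{cor}

We do not prove Carlsson's conjecture in full. The set $Z$ is obtained ineffectively and may contain any given small degree, so Theorem \ref{thm:main} should be regarded as a theorem about highly connected spaces.

\subsection{Weights as a Substitute for a Multigrading}

The bound $2^r$ holds in every characteristic for $\bbz^r$-graded complexes over a polynomial ring; see Boocher--DeVries \cite{BD}. The mechanism is slicing: a multigraded complex in $r$ variables contains two disjoint complexes of the same kind in $r-1$ variables. We borrow this induction, although a space carries no multigrading.

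Its replacement comes from Smith theory. Dwyer--Wilkerson \cite{DW} showed that Steenrod operations recover the grading on the cohomology of a fixed set from localized equivariant cohomology. A free complex has no fixed points. However, if its cohomology falls into widely separated blocks, then each block carries Steenrod operations of bounded degree and behaves as if it had fixed sets. In the limit, the dimensions of these virtual fixed sets are $p$-adic numbers, which we call \defi{weights}.

Weights satisfy an analogue of Borel's dimension formula \cite{Bor}. Given two blocks whose degrees differ by an irrational $p$-adic number, this formula produces a maximal subgroup of $E$ on which two different weights occur. These are the two slices.

Sections \ref{sec:weights} and \ref{sec:rank} carry out this argument for modules over the Steenrod algebra. Section \ref{sec:limits} constructs such modules from a sequence of free complexes, and Section \ref{sec:proofs} deduces the results above.

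\subsection*{Conventions}
Throughout, $p$ is odd, $\kk=\bbf_p$, cohomology has coefficients in $\kk$, and unadorned tensor products are over $\kk$. We write
\[
H^*(BE)=R_E\otimes\Lambda,\qquad R_E=\kk[t_1,\dots,t_r],\qquad \Lambda=\Lambda(s_1,\dots,s_r),\qquad t_j=\beta s_j,
\]
and identify $E^*$ with the span of the $t_j$. A \defi{hyperplane} is a subgroup $E'<E$ of index $p$. Finally, we set $\Gamma=\bbz_p/\bbz_{(p)}$. This group is torsion-free and divisible, so it is a $\bbq$-vector space.

\section{Weights of Modules over the Steenrod Algebra}\label{sec:weights}

This section defines weights and restriction to hyperplanes, and proves the Borel formula. The weights are close relatives of the $p$-adic exponents of stratified bundles introduced by Gieseker \cite{Gie}.

\subsection{Reduced Powers as a Group Action}

We use two kinds of base ring. The first is $R_E$. For the second, let $C\leq E$ have order $p$, let $u\in E^*$ be nonzero on $C$, and let $x_2,\dots,x_r$ be a basis of the linear forms vanishing on $C$. Put
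\[
R_{E,C}=\kk[[x_2/u,\dots,x_r/u]][u^{\pm1}].
\]
This is the degreewise $(x_2,\dots,x_r)$-adic completion of $R_E[u^{-1}]$. It is a regular domain, flat over $R_E$.

In what follows, $A$ denotes $R_E$ or $R_{E,C}$, and $K$ is its fraction field. When $A=R_{E,C}$, we consider only hyperplanes containing $C$. If $t\in E^*$ is an equation of the hyperplane $E'$, then $A/tA$ is $R_{E'}$ or $R_{E',C}$, respectively.

For a commutative $\kk$-algebra $B$, let $G(B)$ be the set of polynomials
\[
f(z)=a_0z+a_1z^p+a_2z^{p^2}+\cdots\in B[z]
\]
such that $f(z)-z$ has nilpotent coefficients. This is a group under composition. We take the opposite group law, so that $G(B)$ acts on the $B$-algebra $R_E\otimes B$ by $t\mapsto f(t)$ for $t\in E^*$. Since $f(t)-t$ is nilpotent, the action extends by a finite Taylor expansion to $A\otimes B$ and $K\otimes B$.

\begin{definition}
A \defi{$G$-module} over $A$ or $K$ is a finitely generated module $M$ with a semilinear action of $G(B)$ on $M\otimes B$, natural in $B$. For $j\in\bbz_p$, the \defi{twist} $M(j)$ is obtained by multiplying the action by the character $a_0^j=\sum_i\binom ji(a_0-1)^i$.

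A $G$-module $M$ over $R_E$ is \defi{graded of degree $d\in\Gamma$} if $M=\bigoplus_{\delta}M_\delta$, where $\delta$ runs over the coset $d\subset\bbz_p$ and $f(z)=a_0z$ acts on $M_\delta$ by $a_0^\delta$.
\end{definition}

\begin{example}\label{ex:milnor}
Let $M$ be a finitely generated, cohomologically graded $A$-module with an action of the reduced powers that satisfies the Cartan formula. No instability condition is imposed. Let $P^I$ denote the Milnor basis, and let $f=a_0(z+\sum_{i\geq1}b_iz^{p^i})$ act by
\[
m\longmapsto a_0^{|m|/2}\sum_I b^IP^I(m).
\]
Milnor's description of the dual Steenrod algebra \cite{Mil} says that this makes $M$ a $G$-module.
\end{example}

A \defi{lattice} in a $G$-module $W$ over $K$ is a finitely generated $G$-stable $A$-submodule that spans $W$. Let $\cC(A)$ be the category of $G$-modules over $K$ that admit a lattice. Lattices induce lattices in subquotients, and graded lattices induce graded lattices of the same degree. In particular, $\cC(A)$ is an abelian category whose objects have finite length.

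\subsection{Weights and Restriction}

We use the standard geometric description of an equivariant module. The group $G(B)$ acts on the set of $\kk$-algebra maps $\iota\colon K\to B$. A $G$-module $W$ over $K$ provides, compatibly with composition, isomorphisms between the fibers $W\otimes_{K,\iota}B$ at points in the same orbit. By Taylor's formula, the stabilizer of $\iota$ is
\[
\mathcal I(B)=\{f\in G(B): f(\iota t)=\iota t\text{ for all }t\in E^*\}.
\]
Thus $\mathcal I$ is a group functor on $K$-algebras that acts linearly on $W$.

The polynomial $\pi(z)=\prod_{t\in E^*}(z-t)$ is additive, and $\pi'(0)\neq0$. Every value of $a_0$ is therefore attained on $\mathcal I$, namely by
\begin{equation}\label{eq:section}
f(z)=z+(a_0-1)\,\pi(z)/\pi'(0).
\end{equation}

\begin{lemma}\label{lem:weight}
If $W\in\cC(A)$ is simple, then there is a unique $w\in\bbz_p$ such that $\mathcal I$ acts on $W$ by the character $a_0^w$.
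\end{lemma}

We call $w$ the \defi{weight} of $W$.

\begin{proof}
The subgroup $\{a_0=1\}$ of $G$ is the increasing union of the finite group schemes with coordinate rings $\kk[a_1,\dots,a_n]/(a_1^{p^n},a_2^{p^{n-1}},\dots,a_n^p)$. These Hopf algebras are connected graded, so the group schemes are unipotent. Hence $\mathcal I_1=\mathcal I\cap\{a_0=1\}$ is an increasing union of unipotent group schemes over $K$. As $W$ is finite-dimensional, $W^{\mathcal I_1}\neq0$.

By \eqref{eq:section}, the quotient $\mathcal I/\mathcal I_1$ is $\bigcup_n\mu_{p^n}$. Finite-dimensional representations of this group are sums of the pairwise distinct characters $a_0^w$, with $w\in\bbz_p$. So for some $w$, the $a_0^w$-eigenspace $W_w$ of $\mathcal I$ is nonzero.

An element of $G(B)$ carrying one point to another conjugates their stabilizers without changing $a_0$. It therefore preserves the $a_0^w$-eigenspaces of the fibers. Eigenspaces commute with extension of scalars from the field $K$, so $W_w$ is $G$-stable. Since $W$ is simple, $W_w=W$.
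\end{proof}

\begin{definition}
Let $\mathsf K(A)$ be the Grothendieck group of $\cC(A)$ modulo the relations $[W]=[W(j)]$ for $j\in\bbz_{(p)}$. It is free abelian on the simple objects up to such twists. Each basis element $W$ has a well-defined weight $w(W)\in\Gamma$. For $x=\sum n_W[W]$ and $w\in\Gamma$, put
\begin{align*}
\rank x&=\sum n_W\dim_KW, & \|x\|&=\sum|n_W|\dim_KW,\\
\pi_wx&=\sum_{w(W)=w}n_W[W], & \tr x&=\sum_{w\in\Gamma}\rank(\pi_wx)\,w\in\Gamma .
\end{align*}
For $d\in\Gamma$, let $\mathsf K_d(E)\subset\mathsf K(R_E)$ be the subgroup spanned by the objects with a graded lattice of degree $d$.
\end{definition}

\begin{lemma}\label{lem:res}
Let $E'$ be a hyperplane with equation $t$. Sending $W$ to the generic fiber of $M/tM$, where $M\subset W$ is any lattice, defines a homomorphism
\[
\Res_{E'}\colon\mathsf K(A)\to\mathsf K(A/tA).
\]
It preserves rank, does not increase $\|\cdot\|$, and sends $\mathsf K_d(E)$ to $\mathsf K_d(E')$. Extension of scalars from $R_E$ to $R_{E,C}$ commutes with $\rank$, with each $\pi_w$, and with $\Res_{E'}$ for $E'\supset C$.
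\end{lemma}

\begin{proof}
The ideal $tA$ is $G$-stable, and $f(t)/t\equiv a_0$ modulo $t$. So $M/tM$ is a $G$-module, and replacing $M$ by $t^nM$ twists it by $n$.

To compare two lattices $M$ and $M'$, we may localize at $(t)$ and assume that $t^nM\subset M'\subset M$. Using the intermediate lattices $M'+t^iM$, we may further assume that $n=1$. The exact sequences
\begin{gather*}
0\to M'/tM\to M/tM\to M/M'\to0,\\
0\to (M/M')(1)\to M'/tM'\to M'/tM\to0
\end{gather*}
then show that the class is independent of the lattice.

Localized lattices are free over the discrete valuation ring $A_{(t)}$. Hence the construction is additive on exact sequences and preserves rank. It sends a simple object to an actual object of the same rank, which gives the statement about $\|\cdot\|$. It also preserves gradings. The last assertion follows from the flatness of $R_E\to R_{E,C}$ and the fact that $\mathcal I$ is defined by the same equations over both fraction fields.
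\end{proof}

\subsection{A Borel Formula}

\begin{prop}\label{prop:borel}
For every $x\in\mathsf K_d(E)$, there is an equality in $\Gamma$
\[
(\rank x)\,d-\tr x=\sum_{E'}\bigl(\tr\Res_{E'}x-\tr x\bigr),
\]
where $E'$ runs over all hyperplanes of $E$.
\end{prop}

\begin{proof}
\textbf{Step 1: Reduction to rank one.} Both sides are additive, so assume that $x=[W]$, where $W$ has dimension $n$ and has a graded lattice $M$ of degree $d$. Let $L\subset\bigwedge^nW$ be the intersection of the modules $\bigwedge^nM_{\mathfrak p}$ over all primes $\mathfrak p$ of height one. This is the reflexive hull of $\bigwedge^nM$. It is $G$-stable and graded, and it is free on one homogeneous generator $e$. The degree $\delta\in\bbz_p$ of $e$ has class $nd$.

Let $w\in\bbz_p$ be the weight of $\bigwedge^nW$. For a hyperplane $E'$ with equation $t$, let $w_t$ be the weight of the generic fiber of $L/tL$. Taking determinants along composition series shows that $w$ has class $\tr x$ and that $w_t$ has class $\tr\Res_{E'}x$. It suffices to prove that
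\[
\delta-w=\sum_t(w_t-w),
\]
where $t$ runs over a set of equations, one for each hyperplane. After twisting $L$ by $-w$, we may assume that $w=0$.

\textbf{Step 2: Frobenius descent.} Let $S$ be obtained from $R_E$ by inverting all nonzero linear forms, and put $L_S=L\otimes_{R_E}S$. The stabilizer of a point $S\to B$ consists of the polynomials $z+g(\pi(z))$, where $g$ is additive with nilpotent coefficients. Every such element is a specialization of one defined over $S\otimes B_0$, for a truncated polynomial algebra $B_0$. This ring embeds in $K\otimes B_0$. Since $w=0$, it follows that all stabilizers act trivially on the fibers of $L_S$.

Fix a power $q$ of $p$. Let $G_q\subset G$ be the subgroup on which the coefficients of $f(z)-z$ have zero $q$th power. The Moore matrix $(t_j^{p^i})$, with $0\leq i<r$ and $1\leq j\leq r$, is invertible over $S$. Hence two points $S\to B$ agree on the subring $S^q$ if and only if some element of $G_q(B)$ carries one to the other. The resulting isomorphism between the fibers of $L_S$ does not depend on the element chosen, because stabilizers act trivially.

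These isomorphisms thus form a descent datum for the faithfully flat map $S^q\to S$. The descended line bundle is free, as $S^q$ is a unique factorization domain. So $L_S$ has a generator $e'$ fixed by $G_q$.

\textbf{Step 3: Comparison of exponents.} The elements $e$ and $e'$ differ by a unit of $S$. After rescaling $e'$, we may write $e=\prod_tt^{m_t}e'$ with $m_t\in\bbz$. Therefore
\[
f\cdot e=\prod_t\bigl(f(t)/t\bigr)^{m_t}e\qquad\text{for all }f\in G_q(B).
\]
Taking $f(z)=a_0z$ with $a_0\in\mu_q$ gives $\delta\equiv\sum_tm_t\pmod q$.

Now reduce modulo one equation $t$, and let $f$ be the element \eqref{eq:section} for the corresponding hyperplane, again with $a_0\in\mu_q$. Then $f(t)/t$ reduces to $a_0$, and all the other factors reduce to $1$. This gives $w_t\equiv m_t\pmod q$. Thus $\delta\equiv\sum_tw_t\pmod q$ for every $q$, as required.
\end{proof}

\section{A Total Rank Inequality for Null Classes}\label{sec:rank}

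We now carry out the slicing argument. Put $\mathsf K_*(E)=\bigoplus_{d\in\Gamma}\mathsf K_d(E)$, an external direct sum. The maps $\pi_w$ and $\Res_{E'}$ act componentwise. For $x=(x_d)$, set
\[
\rank x=\sum_d\rank x_d,\qquad \|x\|=\sum_d\|x_d\|,\qquad \chi(x)=\sum_d(\rank x_d)[d]\in\bbz[\Gamma].
\]
The following condition plays the role of finite length homology.

\begin{definition}
A class $x\in\mathsf K_*(E)$ is \defi{null} if
\begin{equation}\label{eq:null}
\rank\bigl(\pi_{w_1}\Res_{E_1}\pi_{w_2}\cdots\Res_{E_{r-1}}\pi_{w_r}x\bigr)=0
\end{equation}
for all $w_1,\dots,w_r\in\Gamma$ and all chains $E_1<\dots<E_r=E$ in which $E_j$ has rank $j$. For $r=0$, every class is null.
\end{definition}

If $r\geq1$ and $x$ is null, then $\rank x=0$, and the classes $\pi_wx$ and $\Res_{E'}x$ are null. All of this follows by summing \eqref{eq:null} over some of the $w_j$.

\begin{theorem}\label{thm:algebraic}
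Let $E$ have rank $r$, and let $x\in\mathsf K_*(E)$ be null.
\begin{enumerate}
\item If $\chi(x)\neq0$, then $\|x\|\geq2^r$.
\item For $0\leq j<r$, the element $\mu_j(x)=\sum_d(\rank x_d)\,d^j\in\Sym^j_\bbq(\Gamma)$ is zero.
\end{enumerate}
\end{theorem}

\begin{proof}
\textbf{Proof of (1):} We induct on $r$; the case $r=0$ is clear. Let $r\geq1$. Since $\chi(x)=\sum_w\chi(\pi_wx)$, we may replace $x$ by a suitable $\pi_wx$ and assume that $x=\pi_wx$. Put $n_d=\rank x_d$. We have $\sum_dn_d=0$ and $\chi(x)\neq0$, so $n_d\neq0$ for at least two values of $d$.

For each hyperplane $E'$ we have $\chi(\Res_{E'}x)=\chi(x)\neq0$. So there is some $v\in\Gamma$ with $\chi(\pi_v\Res_{E'}x)\neq0$. Suppose that for every $E'$ there is only one such value, say $v_{E'}$. Then, for all $d$,
\[
\tr x_d=n_dw\qquad\text{and}\qquad\tr\Res_{E'}x_d=n_dv_{E'}.
\]
Proposition \ref{prop:borel} gives
\[
n_d\Bigl(d-w-\sum_{E'}(v_{E'}-w)\Bigr)=0\qquad\text{for all }d\in\Gamma .
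\]
As $\Gamma$ is torsion-free, at most one $n_d$ is nonzero. This is a contradiction.

Hence there are a hyperplane $E'$ and weights $v\neq v'$ such that $\chi$ is nonzero on both $\pi_v\Res_{E'}x$ and $\pi_{v'}\Res_{E'}x$. These classes are null, so by induction
\[
\|x\|\geq\|\Res_{E'}x\|\geq\|\pi_v\Res_{E'}x\|+\|\pi_{v'}\Res_{E'}x\|\geq2^{r-1}+2^{r-1}.
\]

\textbf{Proof of (2):} We induct on $j$, for all $E$ at once. We have $\mu_0(x)=\rank x=0$. Let $1\leq j<r$, and let $h$ be the number of hyperplanes. Multiplying the Borel formula for $x_d$ by $d^{j-1}$ and summing over $d$ gives
\[
\mu_j(x)=(1-h)\sum_ww\,\mu_{j-1}(\pi_wx)+\sum_{E'}\sum_ww\,\mu_{j-1}(\pi_w\Res_{E'}x).
\]
Every class on the right is null and $j-1<r-1$, so every term vanishes.
\end{proof}

\section{Limits of Free Actions}\label{sec:limits}

The goal of this section is to attach a null class to a sequence of free $E$-complexes. We assume from now on that $r\geq1$.

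\subsection{Steenrod Operations on Blocks}

Let $\HH$ be the Eilenberg--Mac Lane spectrum of $\kk$. We work with Borel $E$-spectra, that is, functors from $BE$ to spectra. The $\HH$-modules among them form the derived category of $\kk E$-modules. For such a module $F$ and an $E$-space $N$, put
\[
F^*(N)=\pi_{-*}\Map(N_+,F)^{hE}.
\]
This is a module over the Borel cohomology ring $H_E^*(N)$. For the cochain complex $F=\Map(X_+,\HH)$ of an $E$-space $X$, it is $H_E^*(X\times N)$.

Let $F_{\leq b}\to F$ be the truncation that keeps the groups $H^j(X)$ with $j\leq b$. We call $b$ a \defi{$g$-cut} if $H^j(X)=0$ for $b<j\leq b+g$.

\begin{lemma}\label{lem:operations}
Let $F=\Map(X_+,\HH)$, and let $a<b$ be $g$-cuts. Consider the cofiber sequence
\[
F_{\leq a}\to F_{\leq b}\to B .
\]
The Steenrod operations of degree less than $g$ act on $F_{\leq a}^*(N)$, $F_{\leq b}^*(N)$, and $B^*(N)$, naturally in $N$. They satisfy the Cartan formula and all relations of the Steenrod algebra of degree less than $g$. They commute, up to the usual sign, with the maps of the long exact sequence.
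\end{lemma}

\begin{proof}
An operation $\theta$ of degree $q<g$ gives a map of Borel spectra $F\to\Sigma^qF$. The homotopy of $F_{\leq b}$ lies in degrees $\geq-b$, while that of $\Sigma^q(F/F_{\leq b})$ lies in degrees $<-b$. Hence $\theta$ lifts to $F_{\leq b}\to\Sigma^qF_{\leq b}$, uniquely up to homotopy. The same holds for $F_{\leq a}$.

These two maps extend to a map of cofiber sequences. The induced map $B\to\Sigma^qB$ is unique, because the homotopy of $F_{\leq a}$ lies in degrees $\geq-a$ and that of $\Sigma^qB$ lies in degrees $<-a$. Uniqueness gives the relations.

The Cartan formula is an equality between two maps $\HH\wedge F\to\Sigma^qF$. Smashing with $\HH$ does not lower connectivity, so the same uniqueness statements hold for maps out of $\HH\wedge F_{\leq a}$, $\HH\wedge F_{\leq b}$, and $\HH\wedge B$. The formula therefore passes to all three terms.
\end{proof}

\subsection{Removing the Exterior Variables}

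A \defi{Steenrod module} over $A\otimes\Lambda$ is a finitely generated graded module with an action of the Steenrod algebra satisfying the Cartan formula. For such a module $M$, put
\[
V(M)=\bigl(M/(s_1,\dots,s_r)M\bigr)\otimes_AK=V^{\mathrm{even}}(M)\oplus V^{\mathrm{odd}}(M).
\]
The ideal $(s_1,\dots,s_r)$ is stable under the reduced powers. By Example \ref{ex:milnor}, both summands lie in $\cC(A)$. We write
\[
\langle M\rangle=[V^{\mathrm{even}}(M)]-[V^{\mathrm{odd}}(M)]\in\mathsf K(A).
\]

\begin{lemma}\label{lem:free}
For every Steenrod module $M$, the module $M\otimes_AK$ is free over $K\otimes\Lambda$. Consequently $V$ is exact, and $\dim_KV(M)=2^{-r}\rank_AM$.
\end{lemma}

\begin{proof}
The Milnor primitives $Q_0,\dots,Q_{r-1}$ annihilate $A$, so they act $K$-linearly on $M\otimes_AK$. They anticommute, square to zero, and satisfy $Q_is_j+s_jQ_i=t_j^{p^i}$. The Moore matrix is invertible over $K$. Hence the $Q_i$ and $s_j$ define an action of the Clifford algebra $\operatorname{End}_K(K\otimes\Lambda)$. Every module over this algebra is a sum of copies of $K\otimes\Lambda$.
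\end{proof}

Shifting $M$ by one degree exchanges the two summands of $V(M)$ and twists them by $\pm\frac12\in\bbz_{(p)}$. Thus $\langle-\rangle$ is additive on long exact sequences of Steenrod modules.

\subsection{The Null Class of a Convergent Sequence}

Let $(X_n)$ be a sequence of free $E$-complexes with $b(X_n)=\rho$, and let $d_{n,1}\leq\dots\leq d_{n,\rho}$ be their homology degrees, listed with multiplicity. Call the sequence \defi{convergent} if:
\begin{itemize}
\item each $d_{n,i}$ has constant parity and converges to some $d_i\in\bbz_p$;
\item each difference $d_{n,i+1}-d_{n,i}$ is constant or tends to infinity.
\end{itemize}
Every sequence with $b(X_n)$ bounded has a convergent subsequence.

The differences that tend to infinity cut $\{1,\dots,\rho\}$ into \defi{blocks} $J_1<\dots<J_m$. Put $e_l=\sum_{i\in J_l}(-1)^{d_{n,i}}$, and let $\gamma_l\in\Gamma$ be the common class of the numbers $d_i/2$ for $i\in J_l$.

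\begin{prop}\label{prop:class}
For a convergent sequence of free $E$-complexes, there is a null class $x\in\mathsf K_*(E)$ with
\[
\|x\|\leq\rho\qquad\text{and}\qquad\chi(x)=\sum_{l=1}^m\nu_l[\gamma_l],
\]
where $\nu_l\equiv e_l\pmod p$, and $\nu_l=e_l$ if $|J_l|=1$.
\end{prop}

\begin{proof}
Let $F_{n,l}$ be the truncation of $\Map((X_n)_+,\HH)$ that keeps the first $l$ blocks. There are cofiber sequences
\begin{equation}\label{eq:cofiber}
F_{n,l-1}\to F_{n,l}\to B_{n,l}.
\end{equation}
For any fixed $g$, Lemma \ref{lem:operations} applies to them once $n$ is large. Fix a nonprincipal ultrafilter on the indices $n$. Ultraproducts of graded objects will be taken degreewise.

\textbf{Step 1: Construction of $x$.} Let $c_{n,l}=\lfloor d_{n,\min J_l}/2\rfloor$. These integers converge to some $c_l\in\bbz_p$ of class $\gamma_l$. The complexes $\Sigma^{2c_{n,l}}B_{n,l}$ of $\kk E$-modules have cohomology of total dimension $|J_l|$, in degrees independent of $n$. There are only finitely many such complexes up to quasi-isomorphism, since $\kk$ and the relevant Ext groups are finite. On a set of indices in the ultrafilter, we may therefore identify them all with one complex $B_l$.

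Put $M_l=B_l^*(\mathrm{pt})$. The complex $B_l$ is an iterated extension of $|J_l|$ shifts of $\kk$. So $M_l$ is finitely generated over $R_E$, of rank at most $2^r|J_l|$. Each graded piece of $M_l$ is finite, so $M_l$ is its own ultrapower. The operations of Lemma \ref{lem:operations} make it a Steenrod module over $R_E\otimes\Lambda$. Define
\[
x_l=\langle M_l\rangle(c_l)\in\mathsf K_{\gamma_l}(E),\qquad \nu_l=\rank x_l,\qquad x=\sum_lx_l\in\mathsf K_*(E).
\]
By Lemma \ref{lem:free}, $\|x\|\leq\sum_l\dim_KV(M_l)\leq\rho$.

\textbf{Step 2: The ranks $\nu_l$.} If $|J_l|=1$, then $B_l$ is a shift of $\kk$, and $\nu_l=e_l$.

In general, choose homogeneous elements of $M_l$ that give a basis of $V(M_l)$. They define a map to $B_l$ from a sum of shifts of $\kk$ with Euler characteristic $\nu_l$. By Lemma \ref{lem:free}, the cone $D$ of this map has $R_E$-torsion cohomology $D^*(\mathrm{pt})$.

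Up to a shift and perfect complexes, $D$ is a finite $\kk E$-module, and its support variety is proper. By the Avrunin--Scott theorem identifying support and rank varieties \cite[Section 5.8]{Ben}, this module is free over some shifted cyclic subgroup defined over $\overline\kk$. Its dimension is thus divisible by $p$. Perfect complexes also have Euler characteristic divisible by $p$. Hence $p$ divides the Euler characteristic $e_l-\nu_l$ of $D$.

\textbf{Step 3: Completion along a line.} It remains to show that $x$ is null. The attaching maps in \eqref{eq:cofiber} have unbounded degree, but they acquire a limit after completion along a line.

Fix $C\leq E$ of order $p$, with $u,x_2,\dots,x_r$ as in Section \ref{sec:weights}, and put $A=R_{E,C}$. Let $\lambda_j$ be the complex character of $E$ with Euler class $x_j$. For $a\geq1$, form the product of unit spheres
\[
N_a=S(\lambda_2^{\oplus a})\times\dots\times S(\lambda_r^{\oplus a}).
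\]
In $H_E^*(N_a)$ we have $x_j^a=0$, so this ring is finitely generated as a $\kk[u]$-module.

Let $(F_n)$ be one of the sequences $(F_{n,l})$ or $(B_{n,l})$. Each $F_n$ is an iterated extension of at most $\rho$ shifts of $\kk$. Hence the graded pieces of $F_n^*(N_a)[u^{-1}]$ have dimension bounded independently of $n$. The operations of Lemma \ref{lem:operations} extend to this localization by the Cartan formula.

Take the ultraproduct over $n$, and then the degreewise inverse limit over $a$. Both operations are exact, the second because all the groups involved are finite. We obtain graded $A\otimes\Lambda$-modules $\widehat F_l$ and $\widehat B_l$. The whole Steenrod algebra acts on them, with the Cartan formula, and \eqref{eq:cofiber} gives long exact sequences
\begin{equation}\label{eq:les}
\cdots\to\widehat F_{l-1}^{\,j}\to\widehat F_l^{\,j}\to\widehat B_l^{\,j}\to\widehat F_{l-1}^{\,j+1}\to\cdots.
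\end{equation}
Clearly $\widehat F_0=0$. Since $E$ acts freely on the finite-dimensional complex $X_n\times N_a$, the class $u$ is nilpotent in its Borel cohomology. So $\widehat F_m=0$ as well.

\textbf{Step 4: The completed blocks.} By the Gysin sequences, $B_l^*(N_a)$ is the cohomology of the Koszul object of $B_l^{hE}$ on $x_2^a,\dots,x_r^a$, with the usual transition maps. As $M_l$ is finitely generated over the Noetherian ring $R_E$, its higher Koszul homology on these sequences is pro-zero. Therefore
\[
\varprojlim_aB_l^*(N_a)[u^{-1}]=M_l\otimes_{R_E}A .
\]
Multiplication by $u^{-c_{n,l}}$ undoes the shift made in Step 1, and so identifies $M_l\otimes_{R_E}A$ with $\widehat B_l$. In particular, $\widehat B_l$ is finitely generated. By \eqref{eq:les}, so is every $\widehat F_l$. Additivity now gives
\begin{equation}\label{eq:sum}
\sum_l\langle\widehat B_l\rangle=0\qquad\text{in }\mathsf K(A).
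\end{equation}

For $c\in\bbz_p$, let $U_c$ be the $G$-module that is free of rank one over $A$, with $f$ multiplying the generator by $(f(u)/u)^{-c}$. For a fixed $f$, this expression is a locally constant function of $c\in\bbz_p$. The Cartan formula for multiplication by $u^{-c_{n,l}}$ thus shows that the identification above is an isomorphism of $G$-modules
\[
\widehat B_l\cong M_l(c_l)\otimes_{R_E}U_{c_l}.
\]
(For $f(z)=a_0z$, the factors $a_0^{c_l}$ and $a_0^{-c_l}$ cancel, as they should.)

\textbf{Step 5: Nullity.} Take a chain $E_1<\dots<E_r$ and weights $w_1,\dots,w_r$, and apply Steps 3 and 4 with $C=E_1$. The left side of \eqref{eq:null} defines a homomorphism $\phi\colon\mathsf K(A)\to\bbz$. By Lemma \ref{lem:res}, we must show that $\sum_l\phi(x_l\otimes_{R_E}A)=0$.

For each $j$, the form $u$ is invertible in $R_{E_j,C}$, and the elements of the stabilizer $\mathcal I$ for $E_j$ satisfy $f(u)=u$. So the reduction of $U_c$ to $R_{E_j,C}$ has weight $0$. It follows that tensoring with $U_c$ does not change $\phi$. Hence $\phi(x_l\otimes_{R_E}A)=\phi\langle\widehat B_l\rangle$, and \eqref{eq:sum} completes the proof.
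\end{proof}

\section{Applications to Rank Conjectures}\label{sec:proofs}

We now combine Proposition \ref{prop:class} with Theorem \ref{thm:algebraic}.

\begin{proof}[Proof of Theorem \ref{thm:limit}]
We may assume that $r\geq1$. Pass to a convergent subsequence, and let $x$ be the class of Proposition \ref{prop:class}. The coefficient of $[\gamma/2]$ in $\chi(x)$ is congruent to $\sum_{d_i\in\gamma}\epsilon_i$ modulo $p$, so it is nonzero. Theorem \ref{thm:algebraic}(1) gives $\rho\geq\|x\|\geq2^r$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Enumerate $\bbz_{(p)}=\{q_1,q_2,\dots\}$ with $q_1=0$. Choose integers $a_j\geq1$ with $\sum_jp^{-a_j}<\varepsilon$. Put
\[
D_j=q_j+p^{a_j}\bbz_p,\qquad Z_n=\bbz\cap(D_1\cup\dots\cup D_n).
\]
Each $Z_n$ is a union of residue classes modulo a power of $p$ and has density less than $\varepsilon$. We claim that some $Z_n$ has the required property.

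Otherwise, for each $n$ there is a free $E$-complex $X_n$ with $b(X_n)<2^r$ and no reduced homology in the degrees belonging to $Z_n$. Pass to a convergent subsequence. Then $d_1=0$. For $i\geq2$ and $n\geq j$, we have $d_{n,i}\notin D_j$. Since $D_j$ is open, $d_i\notin D_j$ for all $j$, and so $d_i\notin\bbz_{(p)}$.

Thus $d_1$ is the only limit in the coset $\gamma=\bbz_{(p)}$. Theorem \ref{thm:limit} gives $b(X_n)\geq2^r$ along the subsequence, which is a contradiction.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:families}]
Given $\varepsilon>0$, let $Z$ be as in Theorem \ref{thm:main}. Every exceptional $\mathbf n$ lies in some $L_i^{-1}(Z)$. If $\alpha_i$ is a nonzero coefficient of the linear part of $L_i$, then $L_i^{-1}(Z)$ has density at most $|\alpha_i|\varepsilon$. Let $\varepsilon$ tend to $0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:spheres}]
Fix the parities of the $n_j$, and let $k_o$ of them be odd. Rotating the odd-dimensional spheres gives a free action of rank $k_o$. Let $T$ be the set of tuples with these parities for which some free complex of rank $r=k_o+1$ has the given Betti numbers. Let $\overline T$ be its closure in $\bbz_p^k$.

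Suppose that $(m_1,\dots,m_k)\in\overline T$ and that $1,m_1,\dots,m_k$ are linearly independent over $\bbq$. Choose a convergent sequence of free complexes whose tuples tend to this point. The subset sums of the $m_j$ are distinct in $\Gamma$, so every block has one element. Proposition \ref{prop:class} gives a null class $x$ with
\[
\chi(x)=\prod_{n_j\text{ odd}}\bigl(1-[m_j/2]\bigr)\prod_{n_j\text{ even}}\bigl(1+[m_j/2]\bigr).
\]
Apply the ring homomorphism $[d]\mapsto\exp(d)$ from $\bbz[\Gamma]$ to $\prod_j\Sym^j_\bbq(\Gamma)$. The image of $\chi(x)$ is $\sum_j\mu_j(x)/j!$. The product formula shows that its component of degree $k_o$ is nonzero. Since $k_o<r$, this contradicts Theorem \ref{thm:algebraic}(2).

Hence $\overline T$ lies in a countable union of affine hyperplanes, and so has Haar measure zero. Being compact, it is covered by finite unions of residue classes of arbitrarily small density. Therefore $T$ has density zero.
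\end{proof}

\begin{remark}
The cup product of $X$ was never used. The only input beyond the cochain complex is the action of the Steenrod operations in Lemma \ref{lem:operations}. An operation of bounded degree sees a dimension only modulo a bounded power of $p$. This is why large degrees such as $2p^e-1$ are exceptional for our method.
\end{remark}

Higher-order operations can distinguish $p^e$ from $0$, which suggests the following question.

\begin{question}
Given $p$ and $r$, is there an integer $N$ such that $b(X)\geq2^r$ for every $N$-connected free $(\bbz/p\bbz)^r$-complex $X$?
\end{question}

\end{document}
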